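# Null controllability of the fractional heat equation from arbitrary open sets in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the heat equation for the integral (restricted) fractional Laplacian $(-\Delta)^s$ on any bounded open subset of $\mathbb R^n$ is null controllable, in any time and from any nonempty interior or exterior open set, for every non-integer $s>1/2$. Controllability fails for $s\le 1/2$, and we determine the small-time order of the logarithm of the control cost. We also treat Lipschitz coefficients, bounded space-time potentials, measurable control sets and weakly superlinear equations. The main tool is a sharp quantitative form of the antilocality theorem of García-Ferrero and Rüland.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be bounded and open, and let $(-\Delta)^s$ be the Fourier multiplier $|\xi|^{2s}$ on $\mathbb R^n$. For a nonempty open set $O$, the interior and exterior control problems are

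$$\partial_ty+(-\Delta)^sy=1_Og\ \text{ in }\Omega,\qquad y=0\ \text{ outside }\Omega\qquad(O\subset\Omega),\tag{I}$$

$$\partial_ty+(-\Delta)^sy=0\ \text{ in }\Omega,\qquad y=1_Og\ \text{ outside }\Omega\qquad(O\cap\Omega=\emptyset).\tag{E}$$

Such a problem is *null controllable in time $T$* if for each initial state $y_0\in L^2(\Omega)$ some $g\in L^2(O\times(0,T))$ gives $y(T)=0$ in $\Omega$. The *cost* $K_T$ is the least constant for which one can always choose $\|g\|_{L^2}\le K_T\|y_0\|_{L^2}$.

### Previous results

For $n=1$, $\Omega$ an interval and $0<s<1$, null controllability holds if and only if $s>1/2$. This is due to Biccari and Hernández-Santamaría [BH] for (I) and to Warma and Zamorano [WaZ] for (E). Both proofs use one-dimensional eigenvalue asymptotics.

For $n\ge2$ the question is stated as open in [W]. To our knowledge, only approximate controllability has been known from arbitrary open sets. The best null controllability results, due to Biccari, Warma and Zuazua, concern $1/2<s<1$ and need a large control region.

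- The survey [BWZ1, Theorem 3.1] records null controllability of (I) on $C^{1,1}$ domains when $O$ is a neighbourhood of $\partial\Omega$.
- The paper [BWZ2] proves null controllability on smooth domains by a singular boundary control acting on $\{x\in\partial\Omega:x\cdot\nu>0\}$, where $\nu$ is the outer normal.

The survey also asserts that $s>1/2$ is necessary, whereas the later paper describes this as expected. Koenig [K1, K2] proved negative results in settings without boundary. On $\mathbb R^n$, Wang and Zhang [WZ] treat analytic potentials. The *spectral* fractional Laplacian, studied in [MZ, M1], is a different operator: it has the eigenfunctions of the Dirichlet Laplacian, so the Lebeau–Robbiano theory [LR] applies to it.

### Main result

**Theorem 1.** *Let $n\ge1$ and $s\in(0,\infty)\setminus\mathbb N$, and let $\Omega\subset\mathbb R^n$ be any nonempty bounded open set. Let $O$ be nonempty and open. Consider either (I) with $\Omega\not\subset\overline O$, or (E) with $\operatorname{dist}(O,\Omega)>0$.*

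*(a) If $s>1/2$, the problem is null controllable in every time $T>0$. There are $c,C>0$ such that, for all small $T$,*
$$\exp\big(cT^{-1/(2s-1)}\big)\le K_T\le\exp\big(CT^{-1/(2s-1)}\big).$$

*(b) If $s\le1/2$, the problem is not null controllable in any time.*

The set $\Omega$ need not be regular or connected. The side conditions on $O$ do not restrict the positive result, since $O$ may be shrunk. Section 2 states the extensions.

### The idea

García-Ferrero and Rüland [GR1] treat unique continuation for $L^s$, where $L=-\nabla\cdot a\nabla$ and $s>0$ is any non-integer, as boundary unique continuation for a generalised Caffarelli–Silvestre extension. By propagating vanishing through the upper half-space, they obtain *antilocality*: if $u=L^su=0$ on an open set, then $u\equiv0$. The function $u$ need not solve any equation.

This suits the control problem. Observing a solution of $\partial_tu+L^su+qu=0$ on $O$ during a time interval reveals both $u$ and $L^su$ there. We follow the route of [GR1] quantitatively, and show that a function of mean frequency $\mu$ is seen by these two data at cost $e^{C(1+\mu)}$. Dissipation at the rate $\mu^{2s}$ beats this cost exactly when $2s>1$.

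The linear dependence on $\mu$ is essential. Rüland and Salo [RS] proved estimates of this kind for $0<s<1$ with an unspecified power of the frequency. Linear dependence was known for one-dimensional operators such as the Hilbert transform [APS, GR2]. We obtain it in general because we never propagate smallness from the bulk back to the boundary. We use the positivity of the extension operator instead. We also replace the boundary Carleman estimates behind [GR1] by a reduction to one dimension, which needs only Lipschitz coefficients for every $s$.

## 2. Setting and general results

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mathbb R^n)$. Functions on $\Omega$ are extended by zero. Constants $C,c>0$ and $\theta\in(0,1)$ may change from line to line.

Let $a(x)$ be a real symmetric matrix on $\mathbb R^n$ with $\Lambda^{-1}\le a\le\Lambda$ and Lipschitz constant at most $\Lambda$. Let $L=-\nabla\cdot a\nabla$ on $L^2(\mathbb R^n)$, and put $P=L^{1/2}$. Fix any integer $m>\max(s,n/4)$ and set $\|\varphi\|_m=\|(1+L)^m\varphi\|$.

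Let $\mathcal D(O)$ consist of the functions in $\bigcap_k\operatorname{Dom}L^k$ with compact support in $O$. Let $X(O)$ be its closure in $\|\cdot\|_m$. For $L=-\Delta$ these spaces are $C_c^\infty(O)$ and $H_0^{2m}(O)$. We measure the data $(u,L^su)$ on $O$ by the seminorm
$$[u]_O=\sup\big\{|\langle u,\varphi\rangle|+|\langle u,L^s\varphi\rangle|:\ \varphi\in\mathcal D(O),\ \|\varphi\|_m\le1\big\}.$$

Let $V$ be the closure of $\mathcal D(\Omega)$ in $\operatorname{Dom}P^s$. It is dense in $L^2(\Omega)$, as noted after (2.2) below. Let $A$ be the self-adjoint operator on $L^2(\Omega)$ with form $\langle P^su,P^sv\rangle$ on $V$. For $L=-\Delta$ this is the restricted fractional Laplacian.

For real $q\in L^\infty(\Omega\times(0,T))$, the two control problems for the state in $\Omega$ are
$$y'+Ay+qy=1_Og\qquad\text{and}\qquad y'+Ay+qy=-(L^sg)|_\Omega .\tag{2.1}$$
The second is (E), with full state $y+g$. Solutions are the usual variational ones, in $L^2(0,T;V)\cap H^1(0,T;V')$.

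If $L=-\Delta$ and $\operatorname{dist}(O,\Omega)>0$, then $g\mapsto(L^sg)|_\Omega$ is bounded from $L^2(O)$ to $L^2(\Omega)$. Indeed, its kernel is a multiple of $|x-x'|^{-n-2s}$. Thus $L^2$ controls make sense in Theorem 1.

We allow unbounded $\Omega$ under the following condition, which is automatic when $\Omega$ is bounded.

**(G)** *There are $0<r\le1\le R$ such that every point of $\Omega$ lies within distance $R$ of the centre of a ball of radius $r$ contained in $O$.*

**Theorem 2.** *Let $s>1/2$, $s\notin\mathbb N$, and let the open sets $\Omega,O$ satisfy (G). There is $C=C(n,s,m,\Lambda,r,R)$ with the following property. For $T>0$ and bounded real $q$, put*
$$K=\exp\Big(C\big(1+T^{-\frac1{2s-1}}+\|q\|_\infty^{\frac1{2s}}\big)+T\|q_-\|_\infty\Big).$$
*Then every $y_0\in L^2(\Omega)$ can be driven to $y(T)=0$ in (2.1) by a control of norm at most $K\|y_0\|$ in:*

1. *$L^\infty(0,T;L^2(O))$, if $O\subset\Omega$;*
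2. *$L^\infty(O\times(0,T))$, if $O\subset\Omega$ and $O$ is bounded;*
3. *$L^\infty(0,T;X(O))$, if $O\cap\Omega=\emptyset$.*

**Theorem 3.** *Let $L=-\Delta$, $s>1/2$, $s\notin\mathbb N$, and let $\Omega$ be bounded and open. Let $D\subset\Omega\times(0,T)$ have positive measure. Then*
$$\|e^{-TA}u_0\|\le C\,\|e^{-tA}u_0\|_{L^1(D)}\qquad\text{for all }u_0\in L^2(\Omega).$$
*Hence $y'+Ay=1_Dg$ is null controllable in time $T$ with $g\in L^\infty(D)$.*

**Corollary 4.** *Let $L=-\Delta$ and $1/2<s<1$. Let $O\subset\Omega$ be nonempty bounded open sets. Suppose $f\in C^1(\mathbb R)$, $f(0)=0$, and $f(\xi)=o(|\xi|\log^{2s}|\xi|)$ as $|\xi|\to\infty$. For every $T>0$ and real $y_0\in L^\infty(\Omega)$ there are a bounded control $g$ and a bounded solution of $y'+Ay+f(y)=1_Og$ with $y(0)=y_0$ and $y(T)=0$.*

For $s>3/4$ this growth exceeds the $|\xi|\log^{3/2}|\xi|$ allowed in [FZ] for the classical heat equation.

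All the positive results rest on the following estimate.

**Theorem 5 (sharp antilocality).** *Let $s\in(0,\infty)\setminus\mathbb N$ and assume (G). Let $0\ne u\in\operatorname{Dom}P^s$ vanish almost everywhere outside $\Omega$, and put $\mu=(\|P^su\|/\|u\|)^{1/s}$. Then*
$$\|u\|\le e^{C(1+\mu)}\,[u]_O,\qquad C=C(n,s,m,\Lambda,r,R).$$

### Standard facts used

**(T1) Finite speed and Nash's bound** [S, D]. The support of $\cos(\tau P)f$ lies within distance $\sqrt\Lambda|\tau|$ of the support of $f$. Also $\|e^{-tL}\|_{L^2\to L^\infty}\le Ct^{-n/4}$. Since $m>n/4$, the latter gives $\|\varphi\|_\infty\le C\|\varphi\|_m$.

**(T2) Interior propagation of smallness** [ARRV, Section 5]. Let $\nabla\cdot\mathbf a\nabla U=0$ in a bounded connected open set $G$, where $\mathbf a$ is real, symmetric, uniformly elliptic and Lipschitz. For a ball $B\subset G$ and a set $G'\Subset G$,
$$\|U\|_{L^2(G')}\le C\|U\|_{L^2(B)}^\theta\|U\|_{L^2(G)}^{1-\theta}.$$
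The constants depend only on the three sets and on the ellipticity and Lipschitz bounds.

**(T3) The two-constants theorem.** Let $F$ be holomorphic with $|F|\le1$ on a planar domain, and let $|F|\le\varepsilon$ on a segment in that domain. Then $|F|\le\varepsilon^\theta$ on any given compact subset, with $\theta$ depending only on the sets.

**(T4) Propagation from measurable sets** [V, AE]. Suppose $|\partial^\alpha F|\le MC_0^{|\alpha|}|\alpha|!$ on a ball $B_{2\varrho}$ for all $\alpha$. If $S\subset B_\varrho$ and $|S|\ge\beta>0$, then
$$\sup_{B_\varrho}|F|\le CM^{1-\theta}\|F\|_{L^1(S)}^\theta .$$
The constants depend only on $C_0,\varrho,\beta$ and the dimension.

As in [CGT], for real $\psi\in L^1(\mathbb R)$ we write
$$\widetilde\psi(\sigma)=\int\psi(\tau)\cos(\tau\sigma)\,d\tau,\qquad \widetilde\psi(P)f=\int\psi(\tau)\cos(\tau P)f\,d\tau.\tag{2.2}$$
Let $f\in L^2$ have compact support in $\Omega$, and let $\psi$ run through a smooth compactly supported approximate identity. By (T1), $\widetilde\psi(P)f$ eventually lies in $\mathcal D(\Omega)$, and it converges to $f$. So $\mathcal D(\Omega)$ is dense in $L^2(\Omega)$.

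## 3. Proof of Theorem 5

The extension of order $s$ (see [CS] and [GR1, Appendix]) is built from the function
$$\phi(z)=\frac1{\Gamma(s)}\int_0^\infty e^{-t-z^2/(4t)}\,t^{s-1}\,dt=\frac{2^{1-s}}{\Gamma(s)}z^sK_s(z),\qquad z\ge0,$$
where $K_s$ is the modified Bessel function. It is positive and decreasing, $\phi(0)=1$, and $\phi''+\frac{1-2s}{z}\phi'=\phi$. Restricting the integral to $1+z\le t\le2+z$ gives
$$\phi(z)\ge ce^{-2z}.\tag{3.1}$$
Taking the Fourier transform of the Gaussian under the integral gives, for $\eta>0$ and $\sigma\ge0$,
$$\phi(\eta\sigma)=\widetilde{p_\eta}(\sigma),\qquad p_\eta(\tau)=c_s\frac{\eta^{2s}}{(\tau^2+\eta^2)^{s+1/2}},\qquad c_s=\frac{\Gamma(s+1/2)}{\sqrt\pi\,\Gamma(s)}.\tag{3.2}$$

Let $|D|^{2s}$ be the multiplier $|\sigma|^{2s}$ on the line. For $\psi\in C_c^\infty(\mathbb R)$, the function $|D|^{2s}\psi$ is smooth. Outside the support of $\psi$ it is given by
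$$|D|^{2s}\psi(\tau)=k_s\int\frac{\psi(x)}{|\tau-x|^{1+2s}}\,dx,\qquad k_s=-\frac{\Gamma(1+2s)\sin(\pi s)}{\pi}.\tag{3.3}$$
In particular it is integrable. The hypothesis $s\notin\mathbb N$ enters only through $k_s\neq0$.

**Lemma 6.** *Let $\delta,\varepsilon>0$. Let $H$ be an even measurable function on $\mathbb R$ with $|H|\le1$. Suppose that*
$$\Big|\int H\psi\Big|+\Big|\int H\,|D|^{2s}\psi\Big|\le\varepsilon\|\psi\|_{C^{2m}}\tag{3.4}$$
*for all real $\psi\in C_c^\infty(-\delta,\delta)$. Then $|\int Hp_\eta|\le C\varepsilon^\theta$ for $1\le\eta\le2$, where $C,\theta$ depend only on $s,m,\delta$.*

*Proof.* The argument compares two moment expansions, in the spirit of [GR2]. We may assume $\varepsilon<1$. Put $d=\delta/2$. Choose an even $\chi\in C_c^\infty(-\delta,\delta)$ with $0\le\chi\le1$ and $\chi=1$ on $[-d,d]$. Set $W=(1-\chi)H$ and
$$G(x)=\int_d^\infty W(\tau)\big[(\tau-x)^{-1-2s}+(\tau+x)^{-1-2s}\big]d\tau,\qquad F(z)=2\int_d^\infty\frac{W(\tau)\,d\tau}{(\tau^2+z)^{s+1/2}}.$$
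These functions are holomorphic and bounded by $C$ on $\{|x|<3d/4\}$ and $\{\operatorname{Re}z>-d^2/2\}$, respectively.

Let $\psi\in C_c^\infty(-d/2,d/2)$ be real. By (3.3),
$$k_s\int G\psi=\int H\,|D|^{2s}\psi-\int H\,\chi|D|^{2s}\psi .$$
Since $m>s$, we have $\|\chi|D|^{2s}\psi\|_{C^{2m}}\le C\|\psi\|_{C^{4m+1}}$. Applying (3.4) to $\psi$ and to $\chi|D|^{2s}\psi$ gives
$$\Big|\int G\psi\Big|\le C\varepsilon\|\psi\|_{C^{4m+1}}.$$

Take for $\psi$ a mollifier of radius $bd/4$, with $0<b<1$, centred at $x\in[-d/4,d/4]$. Since $G'$ is bounded on $[-d/2,d/2]$,
$$|G(x)|\le Cb+C\varepsilon b^{-4m-2}.$$
Choose $b=\varepsilon^{1/(4m+3)}$ and apply (T3). This gives $|G|\le C\varepsilon^\theta$ on the complex disc $|x|\le d/2$.

Put $M_j=2\int_d^\infty W(\tau)\tau^{-1-2s-2j}d\tau$. For $|x|<d$ and $|z|<d^2$,
$$G(x)=\sum_{j\ge0}\binom{-1-2s}{2j}M_jx^{2j},\qquad F(z)=\sum_{j\ge0}\binom{-s-1/2}{j}M_jz^j.$$
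The first binomial coefficient equals $\prod_{i=1}^{2j}(1+2s/i)\ge1$. Cauchy's estimate therefore gives $|M_j|\le C\varepsilon^\theta(4/d^2)^j$.

The second binomial coefficient grows at most polynomially in $j$. Hence $|F|\le C\varepsilon^\theta$ for $|z|\le d^2/8$. By (T3), a bound of the same form holds on $[1,4]$. Finally,
$$\int Hp_\eta=\int H\chi p_\eta+c_s\eta^{2s}F(\eta^2),$$
and the first term is $O(\varepsilon)$ by (3.4). ∎

*Proof of Theorem 5.* Normalise $\|u\|=1$, and define the extension
$$U(\cdot,\eta)=\phi(\eta P)u,\qquad \eta>0.$$
By the spectral theorem, $\|U(\cdot,\eta)\|\le1$, and $U$ is smooth in $\eta$ with values in $\operatorname{Dom}L$. It solves
$$\partial_\eta(\eta^{1-2s}\partial_\eta U)+\nabla_x\cdot(\eta^{1-2s}a\nabla_xU)=0.\tag{3.5}$$

Choose a maximal $1$-separated family $\{x_j\}$ among the points $x$ with $B(x,r)\subset O$. By (G), the balls $B(x_j,R+1)$ cover $\Omega$. The balls $B(x_j,R+2)$ have bounded overlap. Let $O'$ be the union of the disjoint balls $B(x_j,r/2)$.

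*Step 1: from the boundary into the bulk.* Let $f$ have compact support in $O'$ and $\|f\|=1$. Put
$$H(\tau)=\langle u,\cos(\tau P)f\rangle,\qquad \delta=r/(2\sqrt\Lambda).$$
Then $H$ is even and $|H|\le1$.

For real $\psi\in C_c^\infty(-\delta,\delta)$, the function $\varphi=\widetilde\psi(P)f$ lies in $\mathcal D(O)$ by (T1). It satisfies
$$\|\varphi\|_m\le\|(1-\partial_\tau^2)^m\psi\|_{L^1}\le C\|\psi\|_{C^{2m}}.$$
By (2.2) and (3.2),
$$\int H\psi=\langle u,\varphi\rangle,\qquad\int H\,|D|^{2s}\psi=\langle u,L^s\varphi\rangle,\qquad\int Hp_\eta=\langle U(\cdot,\eta),f\rangle.$$
So (3.4) holds for every $\varepsilon>C[u]_O$. Apply Lemma 6 and take the supremum over $f$:
$$\|U(\cdot,\eta)\|_{L^2(O')}\le C[u]_O^\theta\qquad(1\le\eta\le2).\tag{3.6}$$

*Step 2: through the half-space.* For $1/2<\eta<3$, equation (3.5) is uniformly elliptic with Lipschitz coefficients. By (T2), with constants independent of $j$,
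$$\|U\|_{L^2(B(x_j,R+1)\times(1,2))}\le C\|U\|^\theta_{L^2(B(x_j,r/2)\times(1,2))}\,\|U\|^{1-\theta}_{L^2(B(x_j,R+2)\times(1/2,3))}.$$
Square this, sum over $j$, and use Hölder's inequality for sums. Bounded overlap, the bound $\|U(\cdot,\eta)\|\le1$ and (3.6) give
$$\|U\|_{L^2(\Omega\times(1,2))}\le C[u]_O^\theta.\tag{3.7}$$

*Step 3: positivity.* Since $\|P^su\|=\mu^s$, Chebyshev's inequality gives
$$\|1_{[0,2^{1/s}\mu]}(P)u\|^2\ge3/4.\tag{3.8}$$
The function $\phi$ is positive and decreasing, and $u$ vanishes outside $\Omega$. Therefore
$$\tfrac34\,\phi(2^{1+1/s}\mu)\le\int_1^2\langle\phi(\eta P)u,u\rangle\,d\eta\le\|U\|_{L^2(\Omega\times(1,2))}.$$
By (3.1) and (3.7), $ce^{-C\mu}\le C[u]_O^\theta$. This proves the theorem. ∎

## 4. Proof of Theorem 2

Let $u$ solve $u'+Au+qu=0$. In cases 1, 2 and 3 of Theorem 2, let $\mathcal O(v)$ denote $\|v\|_{L^2(O)}$, $\|v\|_{L^1(O)}$ and $[v]_O$, respectively. We prove the observability inequality
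$$\|u(T)\|\le K\int_0^T\mathcal O(u(t))\,dt.\tag{4.1}$$

Replacing $u$ by $e^{-t\|q_-\|_\infty}u$ accounts for the factor $e^{T\|q_-\|_\infty}$ in $K$ and at most doubles $\|q\|_\infty$. We may thus assume $0\le q\le M$. Then
$$\frac{d}{dt}\|u\|^2+2\|P^su\|^2\le0.\tag{4.2}$$

Let $J=[t_0,t_0+h]\subset[0,T]$, where $0<h\le1$ and $hM\le1/4$. Choose a smooth $\rho$ supported in the interior of $J$, with
$$0\le\rho\le2/h,\qquad\int\rho=1,\qquad|\rho'|\le Ch^{-2}.$$
Put $w=\int\rho(t)u(t)\,dt\in V$. We claim that
$$[w]_O\le Ch^{-2}\int_J\mathcal O(u(t))\,dt.\tag{4.3}$$
In case 3 this is the triangle inequality. In cases 1 and 2, each $\varphi\in\mathcal D(O)$ belongs to $V$, so the equation gives
$$\langle w,L^s\varphi\rangle=\int_J\langle(\rho'-\rho q)u,\varphi\rangle\,dt .$$
Since $\|\varphi\|+\|\varphi\|_\infty\le C\|\varphi\|_m$, (4.3) follows.

The next lemma says that on $J$ the solution either decays by a fixed factor or is observed.

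**Lemma 7.** *With $\kappa=\sqrt3/2$ and $C_1=C_1(n,s,m,\Lambda,r,R)$,*
$$\|u(t_0+h)\|\le\max\Big\{\kappa\|u(t_0)\|,\ \exp\big(C_1h^{-1/(2s)}\big)\int_J\mathcal O(u(t))\,dt\Big\}.$$

*Proof.* We may assume $\|u(t_0)\|=1$ and $\|u(t_0+h)\|^2>3/4$. By (4.2), we have $3/4<\|u(t)\|^2\le1$ on $J$, and $\int_J\|P^su\|^2\le1/8$. The Cauchy–Schwarz inequality gives
$$\int_J\|P^su\|\le(h/8)^{1/2},\qquad\|P^sw\|\le\int_J\rho\,\|P^su\|\le(4h)^{-1/2}.$$

For almost every $t'\in J$ we have $u(t')\in V$. Testing the equation with this fixed function gives, for all $t\in J$,
$$|\langle u(t)-u(t'),u(t')\rangle|\le(h/8)^{1/2}\|P^su(t')\|+hM.$$
Integrating against $\rho(t)\rho(t')\,dt\,dt'$, we obtain
$$\|w\|^2\ge\frac34-\frac1{\sqrt{32}}-\frac14\ge\frac14 .$$
Thus $\|P^sw\|/\|w\|\le h^{-1/2}$. Theorem 5 and (4.3) now give
$$\tfrac12\le\exp\big(Ch^{-1/(2s)}\big)\,Ch^{-2}\int_J\mathcal O(u(t))\,dt .$$
Since $h\le1$, the factor $2Ch^{-2}$ can be absorbed into the exponential. As $\|u(t_0+h)\|\le1$, the lemma follows. ∎

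*Iteration.* We use a variant of the Lebeau–Robbiano scheme [LR, M2]. Put $\varepsilon=C_1^{-1}\log(1/\kappa)$ and
$$h_k=\big(\varepsilon(k+N)\big)^{-2s}\quad(k\ge1),\qquad N=C_2\big(1+T^{-1/(2s-1)}+M^{1/(2s)}\big).$$
Take $C_2$ large in terms of $\varepsilon$ and $s$. Then $h_k\le1$ and $h_kM\le1/4$. Because $2s>1$, also
$$\sum_{k\ge1}h_k\le\frac{\varepsilon^{-2s}N^{1-2s}}{2s-1}\le T.$$

Set $T_0=T$, $T_k=T_{k-1}-h_k$ and $I=\int_0^T\mathcal O(u(t))\,dt$. We have $\exp(C_1h_k^{-1/(2s)})=\kappa^{-k-N}$. So Lemma 7 on $[T_k,T_{k-1}]$ gives
$$\kappa^{k-1}\|u(T_{k-1})\|\le\max\big\{\kappa^k\|u(T_k)\|,\ \kappa^{-N-1}I\big\}.$$
By induction and (4.2), $\|u(T)\|\le\max\{\kappa^k\|u(0)\|,\kappa^{-N-1}I\}$ for every $k$. Letting $k\to\infty$ proves (4.1).

*Duality.* Let $y'+Ay+qy=F$ with $y(0)=y_0$. Let $u$ solve the homogeneous equation with potential $q(\cdot,T-t)$. Then
$$\langle y(T),u(0)\rangle=\langle y_0,u(T)\rangle+\int_0^T\langle F(t),u(T-t)\rangle\,dt.\tag{4.4}$$

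In cases 1 and 2, the observation of $u$ is its restriction to $O$. It lies in $L^1(0,T;L^2(O))$ or $L^1(O\times(0,T))$, respectively. In case 3, the observation is the functional $\varphi\mapsto\langle L^s\varphi,u(t)\rangle$ on the Hilbert space $X(O)$. Its norm is $[u(t)]_O$, because $u=0$ on $O$.

By (4.1), the quantity $-\langle y_0,u(T)\rangle$ is a well-defined functional of the observation, of norm at most $K\|y_0\|$. The Hahn–Banach theorem represents it by a control $g$ in the stated space, with that norm bound. For this $g$, the right side of (4.4) vanishes for all $u(0)$. Hence $y(T)=0$. ∎

Taking $L=-\Delta$ and $q=0$ gives the controllability statement and the upper bound in Theorem 1(a).

## 5. Lower bounds: end of the proof of Theorem 1

From now on $L=-\Delta$. We use two elementary facts in this section and the next.

**(F1) Ehrenpreis cut-offs.** Let $N\ge1$ be an integer, $\varrho>\nu>0$ and $\xi_0\in\mathbb R^n$. There is a smooth $\zeta$ with $0\le\zeta\le1$, equal to $1$ on $B(\xi_0,\varrho-\nu)$ and to $0$ outside $B(\xi_0,\varrho+\nu)$, such that
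$$|\partial_j^k\zeta|\le(CN/\nu)^k\qquad(k\le N).$$
To construct it, convolve $1_{B(\xi_0,\varrho)}$ with $N$ mollifiers of radius $\nu/N$, and put at most one derivative on each.

**(F2)** There is $c_0=c_0(s)\in(0,1)$ such that, for $\xi\in\mathbb R^n\setminus\{0\}$, the function $z\mapsto(|\xi|^2+2z\xi_j+z^2)^s$ is holomorphic for $|z|\le c_0|\xi|$. On that disc it differs from $|\xi|^{2s}$ by at most $|\xi|^{2s}/4$.

Suppose the problem is null controllable in time $T$. The standard converse of the duality argument, which uses the closed graph theorem and (4.4), gives $K_T<\infty$ and
$$\|u(T)\|\le K_T\|\mathcal Cu\|_{L^2(O\times(0,T))}\qquad\text{for }u(t)=e^{-tA}u_0.\tag{5.1}$$
Here $\mathcal Cu=u|_O$ for (I), and $\mathcal Cu=(L^su)|_O$ for (E).

After a translation, $B(0,2r)\subset\Omega\setminus\overline O$ for some $r>0$. Fix $\chi\in C_c^\infty(B(0,2r))$ equal to $1$ on $B(0,r)$. Call $v(t)=e^{-t(-\Delta)^s}v_0$ a *free solution* if $v_0\in\bigcap_kH^k(\mathbb R^n)$. Let
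$$Y=C([0,T];H^{2m})\cap C^1([0,T];L^2),\qquad\|w\|_Y=\sup_t\big(\|w(t)\|_m+\|\partial_tw(t)\|\big).$$

We claim that every free solution satisfies
$$\|v(T)\|\le C(1+T)^2(1+K_T)\,\|(1-\chi)v\|_Y,\tag{5.2}$$
with $C$ independent of $T$.

To see this, put $w=(1-\chi)v$ and $u(t)=e^{-tA}(\chi v_0)$. We have $\chi v(t)\in C_c^\infty(\Omega)$, and
$$(\partial_t+L^s)(\chi v)=-(\partial_t+L^s)w\quad\text{on }\mathbb R^n.$$
Duhamel's formula gives $\|u(t)-\chi v(t)\|\le T\|w\|_Y$. On $O$ we have $\chi v=0$, and hence $L^s(\chi v)=-(\partial_t+L^s)w$ there. The operator $\mathcal C$ is bounded from $L^2(\Omega)$ to $L^2(O)$. It follows that $\|\mathcal Cu(t)\|_{L^2(O)}\le C(1+T)\|w\|_Y$. Together with (5.1) this proves (5.2).

### The case $s\ne1/2$

As in [K2], we use wave packets. For $\nu\ge1$, take $\widehat{v_0}=\zeta$ from (F1), with $|\xi_0|=4\nu$ and $\varrho=2\nu$. Then $\nu\le|\xi|\le7\nu$ on the support of $\zeta$, and
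$$\|v(T)\|\ge ce^{-T(7\nu)^{2s}}.$$

Let $p(\xi)$ be either $|\xi|^{2s}$ or $\xi^\gamma$ with $|\gamma|\le2m$. By (F2), the continuation of $e^{-t|\xi|^{2s}}$ in $\xi_j$ has modulus at most $1$ on a disc of radius $c_0\nu$, for every $t\ge0$. Cauchy's estimate and the Leibniz rule give
$$\big|\partial_j^N\big(p\,e^{-t|\xi|^{2s}}\zeta\big)\big|\le C\nu^{2m}(CN/\nu)^N .$$
Integrating by parts $N$ times in the Fourier integral, we obtain
$$|\partial_x^\gamma v|+|\partial_tv|\le C\nu^{2m+n}\Big(\frac{C_3N}{\nu|x|}\Big)^N\qquad(t\ge0,\ |\gamma|\le2m).$$

Choose $\nu=eC_3N/r$. Then $\|(1-\chi)v\|_Y\le Ce^{-N/2}$ for all large $N$, uniformly in $T$. By (5.2),
$$(1+T)^2(1+K_T)\ge c\exp\big(N/2-C_4TN^{2s}\big).$$
If $s<1/2$, letting $N\to\infty$ contradicts $K_T<\infty$. If $s>1/2$ and $T$ is small, the choice $N=\lfloor(4C_4T)^{-1/(2s-1)}\rfloor$ gives the lower bound in Theorem 1(a).

### The case $s=1/2$

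The obstruction here is complex-analytic, as in the one-dimensional result of [K1]. Every free solution satisfies $|v(0,T+1)|\le C\|v(T)\|$, because the Poisson kernel lies in $L^2$. By (5.2) and the Hahn–Banach theorem, there is $\ell\in Y^*$ with
$$v(0,T+1)=\ell\big((1-\chi)v\big)\qquad\text{for all free solutions }v.$$

Apply this to the multiples of Poisson kernels
$$v_b(x,t)=(t+b)\big(|x|^2+(t+b)^2\big)^{-(n+1)/2},\qquad b>0.$$
We get
$$(T+1+b)^n\,\ell\big((1-\chi)v_b\big)=1.\tag{5.3}$$

If $|\operatorname{Im}b|<r/2$ and $|x|\ge r$, then $\operatorname{Re}(|x|^2+(t+b)^2)\ge\frac34|x|^2$. So $(1-\chi)v_b$ and its derivatives are $O((1+|x|)^{-n-1})$, locally uniformly in $b$. Hence $b\mapsto(1-\chi)v_b$ is holomorphic from this strip into $Y$. By the identity theorem, (5.3) holds throughout the strip. At $b=-T-1$ it reads $0=1$. This contradiction completes the proof of Theorem 1. ∎

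**Remark.** The wave packets also show, for every non-integer $s>0$, that the linear dependence on $\mu$ in Theorem 5 is optimal. Indeed, $u=\chi v_0$ satisfies $\|u\|\ge c$, $\mu\le CN$ and $[u]_O\le Ce^{-N/2}$.

## 6. Proof of Theorem 3

We combine Theorem 5 with interior analyticity and a telescoping argument of the kind used in [AEWZ].

After shrinking $D$, we may assume $D\subset B\times(0,T)$, where $B=B(x_0,r)$, $r\le1$ and $B(x_0,6r)\subset\Omega$. For $\mu\ge1$, let $E_\mu$ be the range of $1_{[0,\mu^{2s}]}(A)$.

Every unit vector in $E_\mu$ satisfies (3.8). For an orthonormal family $(f_j)$ in $L^2(\Omega)$, Bessel's inequality gives $\sum_j|\widehat{f_j}(\xi)|^2\le|\Omega|$. Integrating over $|\xi|\le2^{1/s}\mu$ yields
$$\dim E_\mu\le C\mu^n.\tag{6.1}$$

**Lemma 8.** *Let $Af=\lambda f$, $\|f\|=1$ and $\lambda\le\mu^{2s}$, with $\mu\ge1$. Then for all $\alpha$,*
$$|\partial^\alpha f|\le C^{|\alpha|+1}|\alpha|!\,e^\mu\quad\text{on }B(x_0,4r).$$

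*Proof.* The distribution $g=((-\Delta)^s-\lambda)f$ vanishes in $\Omega$, and $\|g\|_{H^{-2m}}\le2\mu^{2s}$.

Put $N=|\alpha|+2m+n+1$ and $\nu=\mu+N$. Take $\zeta$ from (F1) with $\xi_0=0$ and $\varrho=3\nu$. In terms of Fourier multipliers,
$$f=\zeta(-i\nabla)f+b(-i\nabla)g,\qquad b(\xi)=\frac{1-\zeta(\xi)}{|\xi|^{2s}-\lambda}.$$
By the Cauchy–Schwarz inequality, $|\partial^\alpha\zeta(-i\nabla)f|\le C(4\nu)^N$.

On the support of $b$ we have $|\xi|\ge2\nu$, and hence $\lambda\le|\xi|^{2s}/2$. So the denominator of $b$ has modulus at least $1/4$ on the discs in (F2). Let $|\gamma|\le|\alpha|+2m$. Cauchy's estimate and the Leibniz rule give
$$|\partial_j^N(\xi^\gamma b)|\le(CN)^N|\xi|^{|\gamma|-N}\le(CN)^N|\xi|^{-n-1}\quad\text{for }|\xi|\ge2\nu.$$
The inverse Fourier transform $\check b$ therefore satisfies $|\partial^\gamma\check b(x)|\le(CN/|x|)^N$ for $x\neq0$.

Choose a smooth $\chi_1$ that vanishes on $B(x_0,5r)$ and equals $1$ outside $B(x_0,11r/2)$. Then $g=\chi_1g$. For $x\in B(x_0,4r)$,
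$$|\partial^\alpha b(-i\nabla)g(x)|\le\|g\|_{H^{-2m}}\,\|\chi_1\,\partial^\alpha\check b(x-\cdot)\|_{H^{2m}}\le\mu^{2s}(CN)^N.$$
The lemma follows from $\nu^N\le N!\,e^{\mu+N}$, $N^N\le N!\,e^N$, $\mu^{2s}\le Ce^\mu$ and $N!\le C^{|\alpha|+1}|\alpha|!$. ∎

**Lemma 9.** *Let $\beta>0$, $0<h\le1$ and $\mu=h^{-1/(2s)}$. If $S\subset B\times(0,h)$ and $|S|\ge\beta h$, then*
$$\|v\|\le e^{C\mu}\|e^{-tA}v\|_{L^1(S)}\qquad\text{for all }v\in E_\mu,$$
*where $C$ depends only on $n,s,\Omega,B,\beta$.*

*Proof.* Normalise $\|v\|=1$. The function $u(t)=e^{-tA}v$ is defined for all real $t$. Put $F(x,\tau)=u(x,h\tau/r)$.

Expand $v$ in eigenfunctions. Their eigenvalues are at most $1/h$. By (6.1) and Lemma 8,
$$|\partial_x^\alpha\partial_\tau^kF|\le C^{|\alpha|+k+1}|\alpha|!\,e^{2\mu}$$
on the ball of radius $4r$ about $(x_0,0)$ in $\mathbb R^{n+1}$. The concentric ball of radius $2r$ contains $B\times(0,r)$. The rescaled copy of $S$ has measure at least $\beta r$. So (T4) gives
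$$\sup_{B\times(0,h)}|u|\le Ce^{2\mu}\big(h^{-1}\|u\|_{L^1(S)}\big)^\theta.$$

Now form the time average $w$ of Section 4 on $J=[0,h]$. It lies in $E_\mu$, and $\|w\|\ge e^{-1}$. Theorem 5 and (4.3), with $O=B$, give
$$e^{-1}\le e^{C\mu}\sup_{B\times(0,h)}|u|.$$
Combine the last two inequalities and absorb the power of $h^{-1}=\mu^{2s}$ into the exponential. ∎

*Proof of Theorem 3.* Let $u(t)=e^{-tA}u_0$, and let $D_t$ be the slice of $D$ at time $t$. Choose a Lebesgue point $t_*\in(0,T)$ of $t\mapsto|D_t|$ at which this function has a positive value $2\beta$.

Put $t_k=t_*+2^{-k}$ and $a_k=\|u(t_k)\|$. Let $J_k$ be the second half of $[t_{k+1},t_k]$, so that $|J_k|=2^{-k-2}$. For all large $k$,
$$t_k<T,\qquad |D\cap(B\times J_k)|\ge\beta|J_k|.$$

Fix an integer $Q$ with $Q^{2s-1}>2$. Divide $J_k$ into $Q^k$ intervals of length $h_k=2^{-k-2}Q^{-k}$. One of them, say $I_k$, satisfies $|D\cap(B\times I_k)|\ge\beta h_k$. Put $\mu_k=h_k^{-1/(2s)}$. The choice of $Q$ gives $\mu_k=o(Q^k)$.

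Split $u$ into its components in $E_{\mu_k}$ and $E_{\mu_k}^\perp$. On $J_k$, the second component has norm at most
$$e^{-|J_k|/h_k}a_{k+1}=e^{-Q^k}a_{k+1}.$$
Apply Lemma 9 to the first component, starting at the left endpoint of $I_k$. The norm of that component is nonincreasing in time, so
$$a_k\le e^{C_5\mu_k}\big(\|u\|_{L^1(D)}+e^{-Q^k}a_{k+1}\big).$$

For $k\ge k_0$, with $k_0$ large and independent of $u_0$, we have $C_5\mu_k\le Q^{k-1}/2$. Hence
$$e^{-Q^{k-1}}a_k-e^{-Q^k}a_{k+1}\le e^{-Q^{k-1}/2}\|u\|_{L^1(D)}.$$
Sum over $k\ge k_0$. Since $(a_k)$ is bounded, we obtain $\|u(T)\|\le a_{k_0}\le C\|u\|_{L^1(D)}$. The statement about controls follows from (4.4) as before. ∎

## 7. Proof of Corollary 4

We use the fixed-point argument of [FZ]. Let $b(\xi)=f(\xi)/\xi$, extended continuously at $0$. For large $H$, put
$$M=1+\max_{|\xi|\le H}|b(\xi)|,\qquad T'=\min\{T,\,M^{1/(2s)-1}\}.$$
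The growth assumption gives $M^{1/(2s)}=o(\log H)$. Moreover,
$$T'M\le M^{1/(2s)},\qquad (T')^{-1/(2s-1)}\le T^{-1/(2s-1)}+M^{1/(2s)}.$$

Let $Z$ be the set of real $z\in L^2(\Omega\times(0,T'))$ with $|z|\le H$. For $z\in Z$, apply case 2 of Theorem 2 on $(0,T')$ with $q=b(z)$. Taking real parts, we get a real null control with
$$\|g\|_\infty\le K_H\|y_0\|,\qquad K_H=H^{o(1)},$$
where $K_H$ does not depend on $z$. Let $\Phi(z)$ be the set of trajectories produced by all real null controls obeying this bound. It is nonempty and convex.

For $s<1$ the form of $A$ is a Dirichlet form, so $e^{-tA}$ is a contraction on $L^\infty$. By Duhamel's formula and Gronwall's inequality, every $y\in\Phi(z)$ satisfies
$$\|y\|_\infty\le e^{T'M}\big(\|y_0\|_\infty+TK_H\|y_0\|\big)\le H^{o(1)}.$$
Fix $H$ so large that $\Phi(Z)\subset Z$.

The set $\Phi(Z)$ is bounded in $L^2(0,T';V)\cap H^1(0,T';V')$. By the Aubin–Lions lemma it is relatively compact in $L^2$.

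The graph of $\Phi$ is closed. Indeed, suppose $z_j\to z$ and $y_j\to y$ in $L^2$, with $y_j\in\Phi(z_j)$. Along a subsequence, $b(z_j)\to b(z)$ boundedly and almost everywhere, the controls converge weak-$*$, and $y_j$ converges weakly in the energy space. The equation, the control bound and the values at times $0$ and $T'$ all pass to the limit.

The Kakutani–Fan–Glicksberg theorem, applied on the closed convex hull of $\Phi(Z)$, gives $y\in\Phi(y)$. This $y$ solves the semilinear equation and satisfies $y(T')=0$. Since $f(0)=0$, we may extend $y$ and $g$ by zero up to time $T$. ∎
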